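# Exact trapping constants for random walk on Galton–Watson trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact constants in the $\exp(-cn^{1/3})$ decay of the annealed and quenched return probabilities of simple random walk on a supercritical Galton–Watson tree. We prove a law of large numbers for the maximal displacement of the bridge, whose limit involves the dimension of harmonic measure. We also find the exact Lifshitz constant for the Laplacian of the Erdős–Rényi graph at every non-critical mean degree. When every vertex has at least two children, we show that the maximal displacement has order $n/(\log n)^3$. Only a finite offspring mean is assumed.

## 1. Results

Let $T$ be a Galton–Watson tree with root $o$, non-constant offspring law $(p_k)$, generating function $f$ and mean $1<\mu<\infty$. Write $\mathbf P,\mathbf E$ for its law and expectation, and $\mathcal S$ for the event that it is infinite. Given $T$, let $P_x$ be the law of simple random walk $(X_t)$ started at $x$. Put
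$$R_n=P_o(X_{2n}=o),\qquad M_n=\max_{t\le 2n}|X_t|.$$

### Previous results

Suppose $p_0+p_1>0$. Piau [P] proved $\mathbf E[R_n\mid\mathcal S]\ge e^{-Cn^{1/3}}$, and an upper bound $e^{-cn^{1/3}}$ when $p_0=0$. For bounded offspring laws, such an upper bound follows from Virág [V] in the quenched case and is due to Müller and Stern [MS] in the annealed case. Heydenreich, Müller and Terveer [HMT] proved it in 2026 for all laws with finite mean. They pose the problem of finding matching constants [HMT, Remarks 1.2(v)].

Under a $(1+\delta)$-moment assumption, Rosenberg [R] proved that $M_n$ has order $n^{1/3}$ given $X_{2n}=o$. When $p_0=p_1=0$, he placed $M_n$ between $n^\gamma$ and $n/(\log n)^\beta$ for all $\gamma,\beta<1$.

Let $\sigma_d$ be the limiting eigenvalue distribution of the graph Laplacian of $G(n,d/n)$. The quantity $-\log\sigma_d((0,E])$ has order $E^{-1/2}$ as $E\downarrow0$. This is due to Khorunzhiy, Kirsch and Müller [KKM] for $d<1$, and to [HMT] for $d>1$. Again the upper and lower constants do not match.

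### The constants

Assume $p_0+p_1>0$. Let $\Phi(z)=\mathbf E[z^{|T|};|T|<\infty]$, the smallest nonnegative solution of $s=zf(s)$. Define $u_*>0$ and $V$ by
$$u_*^2=\log\sup_{0<s\le1}\frac{s}{f(s)},\qquad V(u)=-\log\Big(e^{u^2}f'\big(\Phi(e^{u^2})\big)\Big)\quad(0\le u<u_*).$$

If $p_0=0$, then $V(u)=\log(1/p_1)-u^2$. If $p_0>0$, the graph of $V$ is parametrized by
$$u^2=\log\frac{s}{f(s)},\qquad V=\log\frac{f(s)}{sf'(s)},\qquad q\le s<s_*. \tag{1.1}$$
Here $q$ is the extinction probability and $s_*\in(q,1)$ solves $sf'(s)=f(s)$. Since $sf'(s)/f(s)$ has positive derivative, $V(u)\asymp(u_*-u)^{1/2}$ near $u_*$ in this case.

In both cases $V$ is continuous and decreases strictly to $0$, and the following integrals are finite and positive:
$$J=\int_0^{u_*}\sqrt{V(u)}\,du,\qquad L=\int_0^{u_*}\frac{du}{\sqrt{V(u)}}.$$
Set $b=1$ if $p_0>0$ and $b=2$ if $p_0=0$, and put $K=2bJ$. Let $D>0$ be the almost sure dimension of harmonic measure on the boundary of $T$; see (2.4).

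### New results

**Theorem 1 (return probabilities).** If $p_0+p_1>0$, then
$$\lim_{n\to\infty}\frac{\log\mathbf E[R_n\mid\mathcal S]}{n^{1/3}}=-3J^{2/3},\qquad\text{and}\qquad \lim_{n\to\infty}\frac{\log R_n}{n^{1/3}}=-3K^{2/3}\quad\text{a.s. on }\mathcal S.$$

The first limit solves the problem of [HMT].

**Theorem 2 (law of large numbers for the bridge).** Let $p_0+p_1>0$ and
$$r_*=\frac{K^{2/3}}{D}+\frac{bL}{K^{1/3}}.$$
For every $\eta'>0$ there is $c>0$ such that, a.s. on $\mathcal S$, for all large $n$,
$$P_o\big(|M_n/n^{1/3}-r_*|>\eta'\ \big|\ X_{2n}=o\big)\le e^{-cn^{1/3}}.$$

For example, if $p_0=0$ and $a=\log(1/p_1)$, then $J=\pi a/4$, $K=\pi a$ and $r_*=(\pi a)^{2/3}(1/D+1/a)$.

**Theorem 3 (Lifshitz constant).** Let $\mathsf A(d)$ be the area of
$$\{(x,y)\in\mathbb R^2:\ x^2+y^2+e^{-y^2}\le d-\log d\}.$$
Then
$$\lim_{E\downarrow0}\sqrt E\,\log\sigma_d((0,E])=\begin{cases}-\mathsf A(d),&0<d<1,\\ -\mathsf A(d)/2,&d>1.\end{cases}$$

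Bare paths would give the area of the larger disc $x^2+y^2\le d-\log d$, so they are not the dominant configurations. The replica prediction of Bray and Rodgers [BR], as recorded in [KKM, (2.11)], assigns the same constant to $d<1<d'$ when $d-\log d=d'-\log d'$. Theorem 3 shows that these constants differ by a factor of two.

**Theorem 4 (at least two children).** Let $m=\min\{k:p_k>0\}\ge2$, $r=2\sqrt m/(m+1)$ and $\theta_n=n/(\log n)^3$. There is a constant $C$ such that a.s., for all large $n$,
$$\Big|\log R_n-2n\log r+\frac{\pi^2n}{(\log_m\theta_n)^2}\Big|\le C\theta_n$$
and
$$P_o\big(\theta_n/C\le M_n\le C\theta_n\ \big|\ X_{2n}=o\big)\ge1-e^{-\theta_n}.$$

### Outline

Let $N=n^{1/3}$. The likeliest trap that retains the walk for time $2n$ with probability $e^{-N/\ell^2}$ occurs below a given vertex with probability about $e^{-K\ell N}$, and has height about $bL\ell N$ (Section 3). The most accessible such trap lies at depth $K\ell N/D$, and a round trip to it has probability about $e^{-2K\ell N}$ (Sections 2 and 5). A Green function estimate shows that the costs of travelling and of waiting add (Section 4). One then minimizes $2K\ell+\ell^{-2}$.

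Sections 2–6 assume $p_0+p_1>0$. Section 7 is independent of them.

## 2. Hitting probabilities

Write $v^-$ for the parent of $v$, $T_v$ for the subtree rooted at $v$, $[o,v]$ for the ancestral line, and $v\wedge w$ for the last common ancestor. For a finite set $U$, let $\partial U$ be its edge boundary and $\operatorname{vol}U=\sum_{v\in U}\deg v$. If $U$ is connected, its *top* $v_U$ is its vertex closest to $o$. Put
$$\mathcal E(g)=\sum_{\text{edges }xy}(g(x)-g(y))^2,\qquad \|g\|^2=\sum_v g(v)^2,\qquad \|g\|_*^2=\sum_v\deg (v)\,g(v)^2.$$
On a tree, for $g\in\ell^2$ of finite energy,
$$\big|\|g\|_*^2-2\|g\|^2\big|\le2\|g\|\sqrt{\mathcal E(g)}+\mathcal E(g)+2\inf g^2. \tag{2.1}$$
To see this, orient all edges $v\to v'$ towards an end, or towards a minimum of $g^2$ if the tree is finite. Then $\|g\|_*^2=\sum(g(v)^2+g(v')^2)$, and the triangle inequality gives (2.1).

Let $P_U$ be the transition matrix killed outside $U$, and $G^U_z=\sum_{t\ge0}z^tP_U^t$. Let $\lambda(U)$ be the minimum of $\mathcal E(g)/\|g\|_*^2$ over $g$ supported in $U$, so that $1-\lambda(U)$ is the top eigenvalue of $P_U$. Reversibility and the resistance formula for the Green function give
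$$\frac{G_1^U(x,y)}{\deg y}\le\frac{G_1^U(x,x)}{\deg x}\le\operatorname{dist}(x,U^c),\qquad \frac1{\lambda(U)}\le\operatorname{tr}G_1^U\le|U|\operatorname{vol}U. \tag{2.2}$$

Let $F(x,y)$ be the probability of ever hitting $y$ from $x$. Set
$$h(v)=F(o,v),\qquad \rho(x,y)=\sqrt{F(x,y)F(y,x)}.$$
Both $F$ and $\rho$ are multiplicative along geodesics, and $h(v)$ does not depend on $T_v$. Let $h_u$ be the function $h$ of the tree $T_u$. Deleting excursions outside $T_u$ shows that $F(u,w)\le h_u(w)$ for $w\in T_u$.

On a transient tree,
$$\rho(o,v)^2\le(1+|v|\deg o)\,h(v)^2,\qquad \rho(u^-,w)^2\le(|w|-|u|+1)\,h_u(w)^2\quad(w\in T_u). \tag{2.3}$$
For the first bound, $F(v,o)/F(o,v)$ is the ratio of the resistances to infinity from $v$ and from $o$. These differ by at most $|v|$, and the latter is at least $1/\deg o$. For the second, use (2.2) and
$$F(w,u^-)=G_1^{T_u}(u,w)/\deg w\le h_u(w)\,G_1^{T_u}(w,w)/\deg w.$$

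We use two theorems of Lyons, Pemantle and Peres [LPP1, LPP2]. First, a.s. on $\mathcal S$ the walk has positive speed. It therefore converges to a ray $(\xi_k)$. Second, if $H(v)=P_o(\xi_{|v|}=v)$, there is a constant $D\in(0,\infty)$ with
$$-k^{-1}\log H(\xi_k)\to D\quad\text{a.s. on }\mathcal S. \tag{2.4}$$
When $p_0>0$, (2.4) is applied to the leafless Galton–Watson tree of vertices with infinite line of descent, which has the same harmonic measure. Set $H=0$ on finite trees.

**Lemma 5.** Let $a_k(s)=\mathbf E\sum_{|v|=k}h(v)^s$.

(i) There is $C_1$ such that, if $k\ge1$ and $\psi(v)\ge0$ does not depend on $T_v$, then
$$\mathbf E\sum_{|v|=k}h(v)\psi(v)\le C_1\mathbf E\max_{|v|=k}\psi(v).$$
In particular $a_k(1)\le C_1$.

(ii) For every $\zeta>0$ there are $t\in(0,1/2)$ and $C$ with $a_k(1\pm t)\le Ce^{(\zeta\mp D)tk}$ for all $k$. In particular $a_k(3/2)\le Ce^{-ck}$.

*Proof.* The escape probability $e(v)=1-F(v,v^-)$ depends only on $T_v$ and is positive with positive probability. Also
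$$h(v)e(v)\le H(v)\le h(v),\qquad \sum_{|v|=k}H(v)\le1.$$
Inserting the independent factor $e(v)$ proves (i).

Consider the measures $\nu_k=\mathbf E\sum_{|v|=k}h(v)\delta_{-\log h(v)/k}$, which have mass at most $C_1$. Insert instead the factor $e(v)1_{\{e(v)\ge c\}}$, with $c>0$ small. On $\{e(v)\ge c\}$ we have $ch(v)\le H(v)\le h(v)$. So (2.4) shows that the mass of $\nu_k$ outside any neighbourhood of $D$ tends to $0$. Moreover $\nu_k[y,\infty)\le\mu^ke^{-ky}$. Hence, for every real $x$,
$$\limsup_k a_k(1+x/k)=\limsup_k\int e^{-xy}\,\nu_k(dy)\le C_1e^{-xD}.$$

Choose $x>0$ with $2C_1\le e^{x\zeta}$, and then $k_0>2x$ with $a_{k_0}(1\pm x/k_0)\le e^{x(\zeta\mp D)}$. The inequality $h(w)\le h(v)h_v(w)$ and independence give $a_{k+j}(s)\le a_k(s)a_j(s)$ for $s\ge0$. This proves (ii) with $t=x/k_0$. ∎

## 3. The cost of a trap

In Sections 3 and 4, $N$ is any large real number, and
$$\lambda_\ell=\frac1{2\ell^2N^2}.$$

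Given $\delta\in(0,1/3]$, call a finite connected set $U$ *thin* if $|\partial U|\le\delta\operatorname{vol}U$. Then $\operatorname{vol}U\le3|U|$ and $|\partial U|\le3\delta|U|$.

The *shape* of $U$ records its vertices as Ulam–Harris words relative to $v_U$, together with their offspring numbers $k_v$ in $T$. Its *weight* $\operatorname{wt}(U)=\prod_{v\in U}p_{k_v}$ is the probability that this shape occurs at a given vertex. We treat separately *planted* shapes, whose top has a parent edge that belongs to $\partial U$, and *rooted* shapes, whose top is $o$. A *spine* is a union of two descending paths in $U$ that start at its top. The two paths may coincide.

### 3.1 Upper bounds

**Lemma 6.** Let $\mathcal L\subset[0,u_*)$ be finite and $\varepsilon>0$. For $\varphi:U\to\mathcal L$, let $\operatorname{ch}\varphi$ count the edges of $U$ across which $\varphi$ changes. For some $\gamma\in(0,1)$,
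$$\sum_{U,\varphi,S}\operatorname{wt}(U)\,\gamma^{|\partial U|+\operatorname{ch}\varphi}\exp\Big(\sum_{U}\varphi^2+\sum_S\big(V(\varphi)-\varepsilon\big)\Big)<\infty,$$
where the sum is over all shapes $U$, labellings $\varphi$ and spines $S$.

*Proof.* The parent edge contributes a constant factor, so we ignore it. For $u\in\mathcal L$ we have $e^{u^2}f'(\Phi(e^{u^2}))=e^{-V(u)}<1$. We can therefore choose $s_u<1$ slightly larger than $\Phi(e^{u^2})$, and then $\gamma$ small, so that for all $u\in\mathcal L$
$$e^{u^2}f(s_u)+\gamma(1+|\mathcal L|)\le s_u,\qquad e^{u^2+V(u)-\varepsilon}f'(s_u)(1+\gamma|\mathcal L|)\le\kappa<1.$$

Let $A_u(j)$ be the sum without a spine, over shapes of height less than $j$ whose top has label $u$. A child of the top is outside $U$, has label $u$, or has another label. Thus
$$A_u(j+1)=e^{u^2}f\Big(\gamma+A_u(j)+\gamma\sum_{u'\ne u}A_{u'}(j)\Big).$$
By induction, the argument of $f$ never exceeds $s_u$.

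Let $A'(j)$ and $A''(j)$ be the corresponding sums with one path and with an ordered pair of paths, maximized over the top label. A single path either stops at the top or enters one child, so $A'(j+1)\le C+\kappa A'(j)$. Hence $A'$ is bounded.

For a pair, the cases in which a path stops at the top or the paths separate there contribute a bounded amount, because $A'$ is bounded and $f''(s_u)<\infty$. So $A''(j+1)\le C+\kappa A''(j)$, and $A''$ is bounded too. ∎

Take $\mathcal L=\{u_*/2\}$. We obtain $c_0,\delta_0>0$ such that, for $\delta\le\delta_0$,
$$\sum_{U\text{ thin},\ |U|\ge j}\operatorname{wt}(U)\le Ce^{-c_0j}. \tag{3.1}$$
From now on $\delta\le\delta_0$.

The next lemma uses a low-energy function on $U$ as the labelling. For $g:U\to[0,\beta]$, extended by zero, a *crossing* is a path along which $g$ goes from at most $N^{-1/3}$ to at least $\beta-N^{-1/3}$.

**Lemma 7.** Fix $\Gamma,\ell,\varepsilon>0$, $\beta\in(0,u_*)$, a real $\alpha\le V(\beta)$, a real $s$, and $j\in\{1,2\}$. Consider the thin shapes with $|U|\le\Gamma N$ that admit both

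- a function $g:U\to[0,\beta]$ with $\mathcal E(g)\le\lambda_\ell\|g\|_*^2$, and
- a spine $S$ that contains $j$ disjoint crossings and satisfies $\alpha|S|\ge\alpha s\ell N$.

For $\delta$ small and $N$ large, their total weight is at most $e^{-(W\ell-\varepsilon)N}$, where
$$W=\alpha s+2j\int_0^\beta\sqrt{V(u)-\alpha}\,du.$$

*Proof.* We have $\mathcal E(g)=O(1/N)$. Hence each increment $|\nabla g|$ is $O(N^{-1/2})$, and $\sum|\nabla g|=O(1)$ by Cauchy–Schwarz. By (2.1),
$$\|g\|^2\ge\ell^2N^2\mathcal E(g)-O(1).$$
For consecutive vertices $x,y$ of a crossing,
$$\ell^2N^2(g(y)-g(x))^2+V(g(x))-\alpha\ \ge\ 2\ell N\,|g(y)-g(x)|\sqrt{V(g(x))-\alpha}.$$
The increments tend to zero uniformly and have bounded total variation. So the right side sums along a crossing to at least $2\ell N(\int_0^\beta\sqrt{V-\alpha}-o(1))$. Since $V(g)\ge\alpha$ on the rest of $S$,
$$\sum_Ug^2+\sum_SV(g)\ge W\ell N-o(N). \tag{3.2}$$

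Fix $\varepsilon'>0$ and a large integer $k$. For $t\in[0,1)$, round $g$ to
$$\varphi=(\beta/k)\lfloor kg/\beta+t\rfloor\in\mathcal L:=\{0,\beta/k,\dots,\beta\}.$$
If $k$ is large, this changes the left side of (3.2) by at most $\varepsilon'|U|$. The average of $\operatorname{ch}\varphi$ over $t$ is at most $(k/\beta)\sum|\nabla g|$, so some $t$ gives $\operatorname{ch}\varphi=O(1)$.

Apply Lemma 6 with $\mathcal L$ and $\varepsilon'$. Each of our shapes contributes at least
$$\operatorname{wt}(U)\,\gamma^{3\delta\Gamma N+O(1)}\exp\big(W\ell N-2\varepsilon'\Gamma N-o(N)\big)$$
to a finite sum that does not depend on $N$. Choose $\varepsilon'$ small and then $\delta$ small. ∎

An *$\ell$-trap* is a thin set with $|U|\le\Gamma N$, $\partial U\ne\emptyset$ and $\lambda(U)\le\lambda_\ell$. Given $\eta>0$, a planted $\ell$-trap is *long* if its height is at least $(bL+\eta)\ell N$. It is *short* if its part $U'$ within distance $(bL-\eta)\ell N$ of the top already has $\lambda(U')\le\lambda_\ell$.

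**Proposition 8.** For every $\eta>0$ there is $c_\eta>0$ such that, for all $\Gamma,\ell,\varepsilon>0$, small $\delta$ and large $N$:

(a) rooted $\ell$-traps have total weight at most $e^{-(2J\ell-\varepsilon)N}$;

(b) planted $\ell$-traps have total weight at most $e^{-(K\ell-\varepsilon)N}$;

(c) long or short $\ell$-traps have total weight at most $e^{-((K+c_\eta)\ell-\varepsilon)N}$.

*Proof.* Take a nonnegative principal eigenfunction $g$ of $U$, or of $U'$ in the short case. Normalize it to have maximum $\beta$, attained at $x$. Its increments are $O(N^{-1/2})$.

In the rooted case, the path from a boundary edge to $x$ is a crossing and is contained in a spine. In the planted case, the descending path $S_0$ from the top to $x$ is a crossing. If $p_0=0$, prolong $S_0$ downwards until just before the first zero of $g$ below $x$. This is possible because there are no leaves, and it gives a second crossing. Thus $S_0$ contains $b$ disjoint crossings. Lemma 7 with $\alpha=0$ and $\beta$ close to $u_*$ proves (a) and (b).

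Since $|\sqrt{(V-\alpha)_+}-\sqrt V|\le|\alpha|/\sqrt V$, dominated convergence gives
$$\int_0^{u_*}\sqrt{(V-\alpha)_+}=J-\alpha L/2+o(\alpha)\qquad(\alpha\to0).$$
For long traps, add to $S_0$ the path to a deepest vertex. Take $\alpha>0$, $\beta=V^{-1}(\alpha)$ and $s=bL+\eta/2$. For short traps, $S_0\subset U'$. Take $S=S_0$, $\alpha<0$, $\beta$ close to $u_*$ and $s=bL-\eta/2$. In both cases we obtain $W=K+|\alpha|\eta/2+o(\alpha)$, which exceeds $K$ for small $|\alpha|$. ∎

### 3.2 Construction of optimal traps

**Proposition 9.** Fix $\ell,\varepsilon>0$. For large $N$ there is a set $\mathcal A$ of trees with $\mathbf P(\mathcal A)\ge e^{-(K\ell+\varepsilon)N}$ such that, whenever $v\ne o$ and $T_v\in\mathcal A$,
$$P_v(X_{2j}=v)/\deg v\ge N^{-C}(1-\lambda_\ell)^{2j}\qquad\text{for all }j\ge0. \tag{3.3}$$
If $p_0>0$, then also $|T_v|\le CN$ and $\lambda(T_v)\le\lambda_\ell$.

*Proof.* If $p_0=0$, require the tree to begin with a path of $k=\lceil\pi\ell N\rceil$ vertices, each with one child. This has probability $p_1^k=e^{-K\ell N+O(1)}$. The sine eigenfunction, with eigenvalue $\cos(\pi/(k+1))$, gives (3.3).

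Now let $p_0>0$. Define $\Lambda$ and coefficients $w_j\ge0$ by
$$e^{\Lambda(\theta)}=e^\theta f'(\Phi(e^\theta))=\sum_{j\ge1}w_je^{\theta j}\qquad(\theta<u_*^2).$$
Then $V(u)=-\Lambda(u^2)$. Fix $\beta<u_*$, and solve $u'=\sqrt{V(u)}$, $u(0)=0$, until the time $t_\beta$ at which $u=\beta$. We have $u''=-u\Lambda'(u^2)$. Put
$$J_\beta=\int_0^\beta\sqrt V=\int_0^{t_\beta}u'^2\,dt=\int_0^{t_\beta}V(u)\,dt,\qquad I_\beta=\int_0^{t_\beta}u^2\Lambda'(u^2)\,dt.$$
Integration by parts gives $I_\beta=J_\beta-\beta\sqrt{V(\beta)}$. Hence both $I_\beta$ and $J_\beta$ tend to $J$ as $\beta\uparrow u_*$.

Let $k=\lfloor t_\beta\ell N\rfloor$ and $u_i=u(i/(\ell N))$. In a finite tree $T_v$, consider descending paths $v=v_1,\dots,v_{k+1}$ that end at a leaf, and put $m_i=|T_{v_i}\setminus T_{v_{i+1}}|$. The expected number of such paths with prescribed $m_1,\dots,m_k$ is
$$p_0\prod_i w_{m_i}=p_0\exp\Big(-\sum_i\big(m_iu_i^2+V(u_i)\big)\Big)\prod_i w_{m_i}e^{m_iu_i^2-\Lambda(u_i^2)}.$$
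The last product is a probability law under which the $m_i$ are independent, with means $\Lambda'(u_i^2)$ and bounded variances. By Chebyshev's inequality, with probability tending to one under this law,
$$\sum m_i\le CN,\qquad \sum m_iu_i^2=(I_\beta+o(1))\ell N. \tag{3.4}$$
A tree contains at most $CN+1$ paths satisfying (3.4). So one exists with probability at least $\exp(-(I_\beta+J_\beta+o(1))\ell N)$.

Given such a path, let $g=u_i$ on $T_{v_i}\setminus T_{v_{i+1}}$, a set of volume $2m_i$, and let $g(v_{k+1})=u_k$. Then $\mathcal E(g)=(J_\beta+o(1))/(\ell N)$, so
$$\lambda(T_v)\le(J_\beta/I_\beta+o(1))\lambda_\ell.$$
Use this construction with $\ell$ slightly increased and $\beta$ close to $u_*$. This gives every claim except (3.3).

Let $\phi\ge0$ be the principal eigenfunction of $T_v$ with $\|\phi\|_*=1$, so that $\phi\le1$. Summing the eigenvalue equation over $T_v$ gives
$$\phi(v)=\lambda(T_v)\sum_x\deg (x)\phi(x)\ge\lambda(T_v)\ge cN^{-2},$$
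by (2.2). The spectral expansion of $P_{T_v}^{2j}$ now gives (3.3). ∎

## 4. The Green function below the lowest trap

We use Virág's decomposition into islands and ocean [V], as do [MS, HMT]. We include the short proofs.

Let $T$ be infinite and put $\iota(U)=\delta\operatorname{vol}U-|\partial U|$. A finite set $U$ is a *core* if $\iota(U')<\iota(U)$ for all $U'\subsetneq U$. The components of a core are cores and are thin. If $U$ is a core, supermodularity gives
$$\iota(W\cup U)-\iota(W)\ge\iota(U)-\iota(W\cap U)\ge0,$$
and the last inequality is strict unless $U\subset W$. So finite unions of cores are cores.

The components of the union of all cores are the *islands*. The remaining vertices form the *ocean* $O$. By (3.1), a.s. each vertex lies in finitely many thin sets. Hence every island is a finite core, and is thin.

Let $W\subset O$ be finite and let $U$ be the union of the adjacent islands. An inclusion-minimal maximizer of $\iota$ among subsets of $W\cup U$ is a core, so it lies in $U$. Thus $\iota(W\cup U)\le\iota(U)$. It follows that at least $\delta\operatorname{vol}W$ edges join $W$ to $O\setminus W$.

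Let $Q$ be the kernel of the walk observed on $O$. It is reversible for the measure $\deg$, and we have shown that its Cheeger constant is at least $\delta$. Cheeger's inequality [LP, Theorem 6.7] gives
$$\|Q\|_{\ell^2(\deg)}\le1-\delta^2/2. \tag{4.1}$$

**Proposition 10.** Fix $\delta,\Gamma,\ell>0$ and $\varepsilon\in(0,1)$. Let $\Omega\subset T$ be such that every island $I$ meeting $\Omega$ satisfies
$$|I|\le\Gamma N,\qquad \lambda(I\cap\Omega)\ge\lambda_\ell.$$
Put $z=1+(1-\varepsilon)\lambda_\ell$. For large $N$, uniformly in $T$, $\Omega$ and $x,y\in\Omega$,
$$\sqrt{G_z^\Omega(x,y)G_z^\Omega(y,x)}\le N^C\rho(x,y)^{1-\varepsilon}.$$

*Proof.* **Step 1: one island.** Let $U=I\cap\Omega$. We claim that
$$G_z^U\le CG_1^U\quad\text{entrywise}. \tag{4.2}$$
The eigenvalues $\mu_i$ of $P_U$ satisfy $1-z\mu_i\ge\varepsilon(1-\mu_i)$. By (2.2),
$$\frac{\det(1-P_U)}{\det(1-zP_U)}\le\prod_i\Big(1+\frac{\lambda_\ell}{\varepsilon(1-\mu_i)}\Big)\le\exp\Big(\frac{\lambda_\ell}{\varepsilon}\operatorname{tr}G_1^U\Big)\le C.$$

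Let $x_0,\dots,x_j$ be a geodesic in $U$. Extend it to an enumeration of $U$, and put $U_i=U\setminus\{x_0,\dots,x_{i-1}\}$. The last-exit decomposition and Cramer's rule give two identities familiar from Wilson's algorithm:
$$G_z^U(x_0,x_j)=\prod_{i<j}\frac z{\deg x_i}\prod_{i\le j}G_z^{U_i}(x_i,x_i),\qquad \prod_{i<|U|}G_z^{U_i}(x_i,x_i)=\frac1{\det(1-zP_U)}.$$
Every factor increases with $z$, and $z^{|U|}\le C$. This proves (4.2).

If $w\in U$ is adjacent to the ocean and $\tau$ is the exit time from $U$, then (4.2) and (2.2) give
$$E_wz^\tau-1=(z-1)\sum_yG_z^U(w,y)\le C\lambda_\ell\operatorname{vol}U=O(1/N). \tag{4.3}$$

**Step 2: endpoints in the ocean.** For $x,y\in O\cap\Omega$, consider paths in $\Omega$ from $x$ to $y$ that have positive length and no intermediate ocean vertex. Let $Q_z(x,y)$ be the sum of their probabilities, each multiplied by $z^{\text{length}}$.

Then $Q_1\le Q$. The kernel $B=Q_z-Q_1$ is reversible, and $0\le B\le CQ_1$ by (4.2). Its row sums are $O(1/N)$ by (4.3), so $\|B\|=O(1/N)$.

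Choose $C'$ such that $(1+t)^{1/\varepsilon}\le1+C't$ on $[0,C]$, and put $\widetilde Q=Q_1+C'B$. By (4.1), for large $N$,
$$Q_z(x,y)\le Q_1(x,y)^{1-\varepsilon}\widetilde Q(x,y)^\varepsilon,\qquad \|\widetilde Q\|\le1-\delta^2/4.$$
Hölder's inequality, applied to the sum over all sequences of ocean vertices, gives
$$G_z^\Omega(x,y)\le G_1^\Omega(x,y)^{1-\varepsilon}\big[(1-\widetilde Q)^{-1}(x,y)\big]^\varepsilon.$$
Put
$$k_z(x,y)=\sqrt{\deg x/\deg y}\;G_z^\Omega(x,y)=\sqrt{G_z^\Omega(x,y)G_z^\Omega(y,x)}.$$
Symmetrized matrix entries are bounded by the operator norm. Hence $k_1\le C$ and $k_z\le Ck_1^{1-\varepsilon}$ on $O\cap\Omega$.

**Step 3: arbitrary endpoints.** The quantity $k_z(x,y)$ is a sum over paths in which each step $ww'$ has weight $z/\sqrt{\deg w\deg w'}$. Split a path that meets the ocean at its first and last ocean vertices $x',y'$. There are $O(N^2)$ possible pairs.

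Let $a(x,x')$ be the total weight of the initial pieces at $z=1$. It is $O(N^2)$ by (2.2). By (4.2), their weight at $z$ is at most $Ca(x,x')$. The same two bounds hold for the final pieces and for paths that stay inside one island. Write $a_0(x,y)$ for the weight of the latter at $z=1$. Then
$$k_z(x,y)\le Ca_0(x,y)+C\sum_{x',y'}a(x,x')\,k_1(x',y')^{1-\varepsilon}\,a(y,y').$$
This shows $k_1\le k_z\le N^C$. Both $a_0(x,y)$ and $a(x,x')k_1(x',y')a(y,y')$ are at most $k_1(x,y)$, so it also shows $k_z\le N^Ck_1^{1-\varepsilon}$. Finally,
$$k_1(x,y)^2\le\rho(x,y)^2\,k_1(x,x)\,k_1(y,y).\qquad∎$$

## 5. Proofs of Theorems 1 and 2

Let $N=n^{1/3}$ and $\Psi(\ell)=2K\ell+\ell^{-2}$. The unique minimum of $\Psi$ is $3K^{2/3}$, attained at $\ell_*=K^{-1/3}$. Likewise, the minimum of $2J\ell+\ell^{-2}$ is $3J^{2/3}$.

We use repeatedly that nonnegative random variables $Z_n$ satisfy
$$Z_n\le n^2\,\mathbf EZ_n\quad\text{for all large }n,\text{ a.s.} \tag{5.1}$$
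This follows from Markov's inequality and Borel–Cantelli.

### 5.1 Lower bounds

*Annealed.* If $p_0=0$, require the first $k=\lceil\pi\ell N/2\rceil$ vertices to have one child each. This has probability $e^{-2J\ell N+O(1)}$. The cosine eigenfunction gives $R_n\ge k^{-1}\cos^{2n}(\pi/(2k))$.

If $p_0>0$, fix $k\ge2$ with $p_k>0$. Require the root to have $k$ children, the first carrying a tree in the set $\mathcal A$ of Proposition 9 and the second an infinite tree. Then use (3.3).

In both cases $\mathbf E[R_n;\mathcal S]\ge\exp(-(2J\ell+\ell^{-2}+o(1))N)$. Now optimize over $\ell$.

*Quenched.* Fix $0<\zeta<D/2$. For $|v|=k$, let $\hat h(v)\le h(v)$ be the probability that the walk first reaches level $k$ at $v$ and does so by time $k^2$. This depends only on the first $k$ generations. By positive speed, $\sum_{|v|=k}\hat h(v)\to1$ a.s. on $\mathcal S$.

Call $v$ typical if $|\log h(v)+Dk|\le2\zeta k$. By Lemma 5(ii), the sum of $h(v)$ over atypical $v$ has expectation at most $Ce^{-\zeta tk}$, so it tends to zero a.s. By Lemma 5(i) and (5.1), there are eventually at most $Ck^2e^{(D+2\zeta)k}$ typical vertices. Those with $\hat h(v)<e^{-(D+3\zeta)k}$ therefore carry $\hat h$-mass $o(1)$. Hence, a.s. on $\mathcal S$ for large $k$,
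$$\#\{v:|v|=k,\ \hat h(v)\ge e^{-(D+3\zeta)k}\}\ge\tfrac12e^{(D-2\zeta)k}. \tag{5.2}$$

Take $k=\lceil(K\ell+2\varepsilon)N/(D-2\zeta)\rceil$ and condition on the first $k$ generations. When (5.2) holds, the probability that none of these vertices has $T_v\in\mathcal A$ is at most $\exp(-e^{\varepsilon N}/2)$. By Borel–Cantelli, such a vertex $v$ exists for all large $n$.

Choose $s\le k^2\le n$ with $P_o(X_s=v)\ge\hat h(v)/k^2$. Reversibility and (3.3) give
$$R_n\ge P_o(X_s=v)^2\,\frac{P_v(X_{2n-2s}=v)}{\deg v}\ge N^{-C}e^{-2(D+3\zeta)k-N/\ell^2}.$$
Take $\ell=\ell_*$ and let $\varepsilon,\zeta\downarrow0$. We obtain
$$R_n\ge\exp\big(-(3K^{2/3}+o(1))N\big)\quad\text{a.s. on }\mathcal S. \tag{5.3}$$

### 5.2 Upper bounds

Fix $\Gamma$ with $c_0\Gamma>3K^{2/3}+1$, and let $\varepsilon\le1/4$ be small. Then choose $\delta$ so that Proposition 8 holds for the finitely many $\ell\in\varepsilon\mathbb N\cap(0,2\Gamma]$. By (2.2), there are no $\ell$-traps with $\ell>2\Gamma$.

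A *loop* is a path of length $2n$ from $o$ to $o$. It stays within depth $n$, and it visits the top of every island that it meets. Call an island *large* if it has more than $\Gamma N$ vertices. By Lemma 5(i) and (3.1), loops meeting a large island have expected probability at most $Cne^{-c_0\Gamma N}$. They can be discarded in the annealed estimate and, by (5.1), in the quenched estimate.

Let $B$ be either $T$ or a ball around $o$, and consider the remaining loops in $B$. The *class* of such a loop is the largest $\ell\in\varepsilon\mathbb N$ for which it visits an island $I$ with $\lambda(I\cap B)\le\lambda_\ell$. Such an island is an $\ell$-trap, and we call it a *witness*. If there is no such $\ell$, the class is $0$.

The set $\Omega$ of vertices visited by loops of class $\ell$ satisfies the hypothesis of Proposition 10 with parameter $\ell+\varepsilon$. The loops of class $\ell$ that visit both $v$ and $w$ have probability at most
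$$2z^{-2n}G_z^\Omega(o,v)G_z^\Omega(v,w)G_z^\Omega(w,o)\le N^Ce^{-(1-\varepsilon)N/(\ell+\varepsilon)^2}\big[\rho(o,v)\,\rho(v\wedge w,w)\big]^{2-2\varepsilon}. \tag{5.4}$$
Here the degree factors cancel around the cycle, and the three geodesics cover each edge of their union twice. For class $0$ we use (5.4) with $v=w=o$. For other classes we take $v=w$ to be the top of a witness and sum.

*Annealed.* We have $\rho(o,v)^{2-2\varepsilon}\le\rho(o,v)\le(1+n\deg o)h(v)$. Lemma 5(i) and Proposition 8(a),(b) give
$$\mathbf E\Big[\sum_{\ell\text{-traps }U,\ |v_U|\le n}\rho(o,v_U)^{2-2\varepsilon};\ \mathcal S\Big]\le Cn^2e^{-(2J\ell-\varepsilon)N},$$
since $K\ge2J$. Sum (5.4) over the classes, let $n\to\infty$, and then let $\varepsilon\downarrow0$. This gives the annealed upper bound.

*Quenched.* The island containing $o$, if there is one, is a fixed finite set. So all witnesses are planted when $n$ is large. From now on $\sum_U$ runs over the $\ell$-traps with $1\le|v_U|\le n$. By Lemma 5(i), Proposition 8(b) and (5.1), a.s. for large $n$,
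$$\sum_Uh(v_U)\le N^Ce^{-(K\ell-\varepsilon)N}. \tag{5.5}$$
Use (2.3), (5.4) and $\sum h^{2-2\varepsilon}\le(\sum h)^{2-2\varepsilon}$. The probability of class $\ell$ is then at most
$$\exp\big(-N[(1-\varepsilon)\Psi(\ell+\varepsilon)-O(\varepsilon)]\big), \tag{5.6}$$
where the constant in $O(\varepsilon)$ depends only on $K$ and $\Gamma$. The same bound holds for class $0$. Together with (5.3), this proves Theorem 1. ∎

### 5.3 The maximal displacement

Call a set of loops *negligible* if, for some deterministic $c>0$, its probability is a.s. eventually at most $e^{-(3K^{2/3}+c)N}$. By (5.3), it suffices to show that the loops with $|M_n/N-r_*|>\eta'$ are negligible.

Note that $r_*=(K/D+bL)\ell_*$. Choose $\eta\in(0,\ell_*/2)$ such that
$$|(K/D+bL)\ell-r_*|+\eta+\eta\ell<\eta'/2\qquad\text{whenever }|\ell-\ell_*|\le\eta. \tag{5.7}$$
We choose $\varepsilon$ small after $\eta$, and $\delta$ last. By (5.6), classes with $|\ell-\ell_*|>\eta$ are negligible. Fix one of the remaining classes.

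**The height and position of the witness.** For long or short traps, Proposition 8(c) improves (5.5) by a factor $e^{-c_\eta\ell N}$, where $c_\eta$ does not depend on $\varepsilon$. So loops with a long or short witness are negligible.

Next choose $\zeta$ so small that, for $\ell\le2\ell_*$,
$$(D-\zeta)(K\ell/D+\eta)\ge K\ell+D\eta/2,\qquad (D+\zeta)(K\ell/D-\eta)\le K\ell-D\eta/2.$$
Take $t$ from Lemma 5(ii). Let $\sum^+$ run over the traps with $|v_U|\ge(K\ell/D+\eta)N$, and $\sum^-$ over those with $|v_U|\le(K\ell/D-\eta)N$. By Lemma 5(ii), Proposition 8(b) and (5.1),
$$\sum\nolimits^\pm h(v_U)^{1\pm t}\le N^C\exp\big(-N[(1\pm t)K\ell+tD\eta/2-\varepsilon]\big).$$
Now use $\sum h^{2-2\varepsilon}\le(\sum h^{1\pm t})^{(2-2\varepsilon)/(1\pm t)}$. This improves the exponent in (5.6) by a positive amount that does not depend on $\varepsilon$. So these witnesses are negligible too.

We may therefore assume that the witness $U$ is neither long nor short, and that $||v_U|-K\ell N/D|\le\eta N$.

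**The bridge goes far enough.** Take $B$ to be the ball of radius $(r_*-\eta')N$. A witness has $\lambda(U\cap B)\le\lambda_\ell$. By (5.7), if its top is in the stated position then it is short. Thus the loops in $B$ are negligible.

**The bridge goes no further.** Take $B=T$, and consider a loop with $M_n\ge(r_*+\eta')N$. By (5.7), the set $\widehat U=[o,v_U]\cup U$ lies within depth $(r_*+\eta'/2)N$.

Let $k=\lfloor\eta'N/4\rfloor$, and let $\mathcal N(U)$ be the set of vertices outside $\widehat U$ whose parent is in $\widehat U$. For some $u\in\mathcal N(U)$, the loop visits a vertex $w\in T_u$ with $|w|=|u|+k$. Since $v_U\wedge w$ lies on $[o,u^-]$, (2.3) gives
$$\rho(v_U\wedge w,w)^{2-2\varepsilon}\le(k+1)\,h_u(w)^{3/2}.$$
Put
$$Y(u)=\sum_{w\in T_u,\ |w|=|u|+k}h_u(w)^{3/2},\qquad Z(U)=\sum_{u\in\mathcal N(U)}Y(u).$$
By (5.4), the probability of these loops is at most
$$N^Ce^{-(1-\varepsilon)N/(\ell+\varepsilon)^2}\Big(\max_Uh(v_U)\Big)^{1-2\varepsilon}\sum_Uh(v_U)Z(U). \tag{5.8}$$

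We claim that
$$\mathbf E\sum_Uh(v_U)Z(U)\le Cn^2e^{-(K\ell-\varepsilon)N}a_k(3/2). \tag{5.9}$$
There are at most $\Gamma N$ vertices $u\in\mathcal N(U)$ with parent in $U$. Given the shape of $U$, their subtrees are Galton–Watson trees independent of $h(v_U)$, and each $Y(u)$ has mean $a_k(3/2)$. This bounds their contribution.

For the other $u$, first sum out the shape of $U$, which is independent of $h(v_U)$ and $Y(u)$. Write $v=v_U$ and $y=u^-$, and use $h(v)\le h(y)h_y(v)$. Apply Lemma 5(i) in $T_y$, with $\psi(v)$ the sum of $Y$ over the children of $y$ that are not on $[o,v]$. This function does not depend on $T_v$, and its maximum has mean at most $\mu a_k(3/2)$. Summing over $y$ and over the depth of $v$ proves (5.9).

Now $a_k(3/2)\le Ce^{-ck}$, with $c$ independent of $\varepsilon$. By (5.1), (5.5) and (5.9), the bound (5.8) is negligible for small $\varepsilon$. This proves Theorem 2. ∎

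## 6. Proof of Theorem 3

Let $T$ have Poisson($d$) offspring. We use the following standard facts.

- The Laplacian $\Delta$ of $T$ is essentially self-adjoint on finitely supported functions, and $\sigma_d$ is its expected spectral measure at $o$; see [HMT, §1.2].
- The law of $T$ is unimodular. The map $A\mapsto\mathbf E A(o,o)$ is a finite trace on the von Neumann algebra of bounded equivariant operators [AL, §5]. Hence, for equivariant projections, $\operatorname{ran}\Pi\cap\ker\Pi'=\{0\}$ implies $\mathbf E\Pi(o,o)\le\mathbf E\Pi'(o,o)$.

Assume first that $d>1$. Formula (1.1) becomes $u^2+V+e^{-V}=d-\log d$, so $\mathsf A(d)=4J$. Put $N=E^{-1/2}$ and $\Pi=1_{(0,E]}(\Delta)$. We prove
$$\mathbf E[\Pi(o,o);\mathcal S]=e^{-(2J+o(1))N},\qquad \mathbf E[\Pi(o,o);\mathcal S^c]=e^{-(4J+o(1))N}. \tag{6.1}$$
This gives the theorem for $d>1$. It also gives it for $d<1$, because a subcritical Poisson tree is the supercritical one with the same value of $d-\log d$, conditioned on extinction.

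Fix $\Gamma$ with $c_0\Gamma>4J$.

**Infinite trees, upper bound.** Let $\ell=1-2\varepsilon$. Let $\Omega$ be the complement of the islands that are large or are $\ell$-traps. This set does not depend on the choice of root. By Proposition 10, $G_z^\Omega$ is finite, so $\|P_\Omega\|\le1/z$.

Suppose $g\in\operatorname{ran}\Pi$ vanishes outside $\Omega$. Then $\mathcal E(g)\le E\|g\|^2$, while (2.1) gives
$$\mathcal E(g)\ge(1-1/z)\|g\|_*^2\ge\Big(\frac{1-\varepsilon}{(1-2\varepsilon)^2}-o(1)\Big)E\|g\|^2.$$
So $g=0$ for small $E$. The trace comparison, Proposition 8(a) and (3.1) give
$$\mathbf E[\Pi(o,o);\mathcal S]\le\mathbf P(o\notin\Omega,\ \mathcal S)\le2e^{-(2J\ell-\varepsilon)N}.$$

**Finite trees, upper bound.** By (3.1) we may assume $|T|\le\Gamma N$. An eigenfunction with eigenvalue in $(0,E]$ changes sign. Its positive and negative parts $g_\pm$ each satisfy $\mathcal E(g_\pm)\le E\|g_\pm\|^2$. Rescale each to have maximum $\beta<u_*$, and let $g$ be their sum. Then $\mathcal E(g)\le E\|g\|^2$.

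The increments of $g_\pm$ are $O(N^{-1/2})$, so the path between the two maxima contains two disjoint crossings. By (2.1), Lemma 7 applies to the thin set $U=T$ with $j=2$, $\alpha=0$ and any fixed $\ell<1$. Let $\ell\uparrow1$ and $\beta\uparrow u_*$.

**Lower bounds.** Take $\mathcal A$ from Proposition 9 with $\ell>1$. If $T_v\in\mathcal A$, then by (2.1) it supports a function $g\ne0$ with $\mathcal E(g)\le(1-c)E\|g\|^2$, where $c=c(\ell)>0$.

Suppose the root has exactly two children, both carrying trees in $\mathcal A$. The two test functions have non-adjacent supports, so $\Delta$ has an eigenvalue in $(0,E]$ by min–max. Unimodularity gives
$$\mathbf E[\Pi(o,o);\mathcal S^c]=\mathbf E\big[|T|^{-1}\operatorname{tr}\Pi;\ \mathcal S^c\big]\ge\mathbf P(\mathcal A)^2/(CN).$$

Suppose instead that the first child $v$ carries a tree in $\mathcal A$ and the second an infinite tree. Then $\ker\Delta=\{0\}$, so $\|\Pi g\|^2\ge c\|g\|^2$. Hence $\sum_{x\in T_v}\Pi(x,x)\ge c$.

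On infinite trees, let each vertex $y$ send mass $\Pi(x,x)$ to every $x$ in a component of $T\setminus\{y\}$ of size at most $CN$. A vertex $x$ receives from at most $CN$ vertices, since they all lie within distance $CN$ along any fixed ray from $x$. The mass transport principle gives
$$CN\,\mathbf E[\Pi(o,o);\mathcal S]\ge c\,p_2(1-q)\,\mathbf P(\mathcal A).$$
Letting $\ell\downarrow1$ and $\varepsilon\downarrow0$ completes (6.1). ∎

## 7. Proof of Theorem 4

Here $m\ge2$ and $p_m<1$. Corrections of order $n/(\log n)^2$ to the exponential decay appear in [R] and, for lamplighter walks on trees, in [AP]. To locate the bridge we need precision $n/(\log n)^3$. The next estimate provides it.

**Proposition 11.** There are $C_0,C,c>0$ such that a.s., for all large $R$ and all $n$, with $\omega=\pi/(\log_mR+C_0)$,
$$P_o(X_{2n}=o,\ M_n\le R)\le C(r\cos\omega)^{2n},$$
$$P_o(X_{2n}=o,\ M_n=R)\le Ce^{-cR}(r\cos\omega)^{2n}.$$

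*Proof.* **Geometry.** Call a vertex *deep* if it and all its descendants within $j$ generations have exactly $m$ children. Otherwise call it *shallow*. If $j$ is a large constant, then a.s. for large $R$:

(G1) No connected set of $R$ deep vertices has its top within depth $R$.

(G2) For every $|v|=R$, at least $R/2$ vertices of $(o,v]$ are shallow.

For (G1), there are at most $(em)^R$ candidate sets with a given top. Each forces $Rm^j$ specified vertices to have $m$ children, namely the $j$-th generation descendants of its members. So (G1) fails with probability at most $(R+1)(em\mu)^Rp_m^{Rm^j}$.

For (G2), a specified set of at least $R/2$ deep vertices on $(o,v]$ forces the same of at least $(m^j-1)R/2$ vertices off $[o,v]$. So (G2) fails with probability at most $(2\mu)^Rp_m^{(m^j-1)R/2}$. Both bounds are summable when $j$ is large.

**A recursion.** Kill the walk beyond depth $R$, and put $z=1/(r\cos\omega)$. For $1\le|v|\le R$, let $x_v/\sqrt m$ be the generating function at $z$ of the first passage time from $v$ to $v^-$. Put $x_v=0$ for $|v|>R$. If $v$ has $k$ children $w$, then
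$$x_v=\Big(\frac{2(k+1)}{m+1}\cos\omega-\frac1m\sum_wx_w\Big)^{-1}, \tag{7.1}$$
provided the bracket is positive. Note that
$$\frac{2(k+1)}{m+1}-\frac km=1+\frac{(k-m)(m-1)}{m(m+1)}. \tag{7.2}$$

There is $c_1\in(0,1)$ such that, for all sufficiently small $\eta$ and $\omega$:
$$\text{if $v$ is shallow and $x_w\le1+\eta$ for all its strict descendants, then }x_v\le1-c_1. \tag{7.3}$$
Indeed, at a vertex with $k>m$, (7.1) and (7.2) give $x\le1-c$. At a vertex with $k=m$ that has a child with $x\le1-c$, the bracket in (7.1) is at least $1+c/(2m)$. Iterate this at most $j$ times.

For deep vertices we use
$$\chi(t)=\frac{\sin\omega t}{\sin\omega(t+1)}=\cos\omega-\sin\omega\,\cot\omega(t+1).$$
It satisfies $\chi(t+1)=1/(2\cos\omega-\chi(t))$. On the interval $0\le t\le\pi/\omega-1-1/\eta$ we have $-\cot\omega(t+1)\le\eta/\omega$. So on this interval $\chi$ is increasing, and
$$\frac t{t+1}\le\chi(t)\le1+\eta,\qquad \chi''\le2\eta\chi'.$$
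If $2\eta\le\log m$, it follows that $s\mapsto\chi(\log_ms)$ is concave on the corresponding range.

Put $A=m^{1/c_1}$. Define $s_v=A$ if $v$ is shallow or $|v|>R$. Otherwise let $s_v$ be the sum of $s_w$ over its children. By (G1), $s_v\le AmR$. Choose $C_0=\log_m(Am)+1+1/\eta$, so that every $\log_ms_v$ lies in the interval above.

Induction from depth $R$ towards the root now gives
$$x_v\le\chi(\log_ms_v)\le1+\eta. \tag{7.4}$$
For shallow $v$ this follows from (7.3), since $\chi(1/c_1)\ge1-c_1$. For deep $v$, concavity gives $\frac1m\sum_wx_w\le\chi(\log_ms_v-1)$, and we apply (7.1).

Let $G$ be the killed Green function at $z$. The generating function of the first return to $o$ is at most $(1+\eta)(m+1)/(2m\cos\omega)\le4/5$. Hence $G(o,o)\le5$, which is the first bound.

**Reaching depth $R$.** Let $y_v=1+2\eta-x_v\in[\eta,2]$. By (7.1),
$$\frac{x_v}m\sum_wy_w=1-x_v\Big(\frac{2(k+1)}{m+1}\cos\omega-(1+2\eta)\frac km\Big).$$
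For $k>m$ the bracket is at least $1$, so the expression is at most $y_v$. For $k=m$ and $\omega\le\eta/2$, it is at most $y_v+3\eta^2\le(1+3\eta)y_v$. Iterating gives
$$\sum_{|v|=R}\ \prod_{w\in(o,v)}\frac{x_w}m\le\frac{2\deg o}{\eta}(1+3\eta)^R. \tag{7.5}$$

At depth $R$ we have $x_v\deg v=(m+1)/(2\cos\omega)\le m$. By (G2), (7.3) and (7.4),
$$\prod_{w\in(o,v]}x_w\le(1+\eta)^R(1-c_1)^{R/2}.$$
Reversibility and (7.5) now give
$$\sum_{|v|=R}G(o,v)G(v,o)=G(o,o)^2\sum_{|v|=R}\frac{\deg v}{\deg o}\prod_{w\in(o,v]}\frac{x_w^2}m\le C\big[(1+3\eta)(1+\eta)\sqrt{1-c_1}\big]^R.$$
The left side is at least $z^{2n}P_o(X_{2n}=o,M_n=R)$. Since $c_1$ does not depend on $\eta$, a small choice of $\eta$ proves the second bound. ∎

**Lower bound on $R_n$.** Keep the first two children of every vertex. This gives $2^R$ vertices $v$ at depth $R$. For each, the product $\prod_{w\in[o,v)}(k_w+1)$ has mean $(\mu+1)^R$. By Markov's inequality and Borel–Cantelli, a.s. for large $R$ at least half of these products are at most $(\mu+2)^R$.

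Let $k=\lfloor\log_mR-C\rfloor$, with $C$ so large that $p_m^{m^k}\ge(2/3)^R$. By conditional independence and Borel–Cantelli, eventually one of these vertices $v$ has only vertices with $m$ children in the first $k$ levels of $T_v$.

The walk killed outside those levels has a radial sine eigenfunction with eigenvalue $r\cos(\pi/(k+1))$. Its normalized squared mass at $v$ is at least $ck^{-3}$. Let the walk go straight to $v$, make a loop inside those levels, and come straight back. For $R\le n$ this gives
$$R_n\ge e^{-CR}\big(r\cos(\pi/(k+1))\big)^{2n}.$$
Take $R=\lceil\theta_n\rceil$ and put $H_n=\log_m\theta_n$. Then
$$R_n\ge r^{2n}\exp\big(-\pi^2n/H_n^2-C\theta_n\big). \tag{7.6}$$

**Conclusion.** By the first bound of Proposition 11, loops in any fixed ball are exponentially negligible compared with (7.6).

For larger $R\le n$, write $R=\theta_nm^t$. We have $\cos^{2n}\omega\le e^{-n\omega^2}$, and convexity gives
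$$(H_n+t+C_0)^{-2}\ge H_n^{-2}-2(t+C_0)H_n^{-3}.$$
The second bound of Proposition 11 therefore yields
$$P_o(X_{2n}=o,\ M_n=R)\le Cr^{2n}\exp\Big(-\frac{\pi^2n}{H_n^2}+\theta_n\big[\kappa_n(t+C_0)-cm^t\big]\Big),$$
where $\kappa_n=2\pi^2n/(\theta_nH_n^3)\to2\pi^2(\log m)^3$.

The square bracket is bounded above, and it tends to $-\infty$ as $t\to\pm\infty$, uniformly in large $n$. Summing over $R\le n$ and comparing with (7.6) proves both assertions of Theorem 4. ∎
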